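\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\pdeg}{pardeg}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bl}{\boldsymbol{l}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
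\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\MPC}{\mathcal{M}^{\bal}_{\mathrm{PC}}}

\begin{document}

\title[Coherent cohomology of moduli of parabolic connections]{Coherent cohomology of moduli spaces of parabolic connections over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, locally on an arbitrary base, the cohomology of the structure sheaf of the moduli stack of semistable parabolic connections on a curve is the de Rham cohomology of the Hitchin base. The exponents and the weights are arbitrary, and irregular poles are allowed. In particular, the algebra of regular functions consists of the constants in characteristic zero, while in every positive characteristic it is a polynomial ring generated by invariants of the $p$-curvature.
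\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g$ over an algebraically closed field $k$, with a reduced divisor $D$ of degree $n\geq 1$. The moduli space $\MPC(\bnu,\nabla_L)$ of $\bal$-stable parabolic connections of rank $r\geq 2$, with exponents $\bnu$ and determinant $(L,\nabla_L)$, was constructed in \cite{IIS} and \cite{In}. Over $\mathbb C$, and for generic $\bnu$, it is biholomorphic to an affine variety. Nevertheless it has few algebraic functions. Biswas, Inaba, Komyo and Saito proved in \cite[Theorem 5.22]{BIKS} that
\begin{equation}\label{eq:BIKS}
\mathrm{tr.deg}_k\,\Gamma\big(\MPC(\bnu,\nabla_L),\cO\big)\ \leq\ (r^2-1)(g-1)+\frac{nr(r-1)}{2}.
\end{equation}
They assume that $r$ is invertible in $k$, and that $\bnu$ satisfies a genericity condition which makes every connection irreducible. They also assume that $g\geq 2$, or that $g=1$, $n\geq 2$, $n+r\geq 5$, or that $g=0$, $n\geq 3$, $n+r\geq 7$.

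In this paper we determine this ring, and all the higher cohomology of the structure sheaf, without these assumptions. We only require $2g-2+n>0$. The right side of \eqref{eq:BIKS} is the dimension of the Hitchin base
\[
B^\circ=\bigoplus_{j=2}^r H^0\big(X,K_X^{j}((j-1)D)\big).
\]
Replace $k$ by any commutative ring $R$ over which these summands are free, and let $\cM(L)^\sst_1$ be the moduli stack of semistable parabolic connections with exponents $\bnu$ and determinant $(L,\nabla_L)$. Our main result, Theorem \ref{thm:main}, is an isomorphism
\begin{equation}\label{eq:intro}
\RG\big(\cM(L)^\sst_1,\cO\big)\ \cong\ \big(\Omega^\bullet_{R[B^\circ]/R},\,d\big)
\end{equation}
in the derived category of $R$-modules. The theorem also covers the stack of all connections, the case where the determinant varies, and poles of higher order.

Over a field, \eqref{eq:intro} has the following consequences (Corollary \ref{cor:field}). In characteristic zero, the only regular functions are the constants, and the higher cohomology vanishes. In characteristic $p>0$, even if $p$ divides $r$, the regular functions form a polynomial ring in $\dim B^\circ$ variables, and $H^i$ is a free module of rank $\binom{\dim B^\circ}{i}$ over it. These statements apply to $\MPC(\bnu,\nabla_L)$ whenever $\bnu$ or $\bal$ is generic. The statements on functions apply to it for all $\bnu$ and $\bal$ when $(r-1)(2g-2+n)\geq 3$, a range which contains that of \cite{BIKS} (Corollary \ref{cor:space}). So the left side of \eqref{eq:BIKS} is zero in characteristic zero, and \eqref{eq:BIKS} is an equality in positive characteristic. In mixed characteristic, \eqref{eq:intro} determines all the torsion in the cohomology.

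Several cases in characteristic zero were known. The rank one case is due to Laumon \cite{La2} and Coleman \cite{Co}. Biswas and Raghavendra showed that the functions are constant for central residues when $g\geq 3$ \cite{BR}. Arinkin computed the cohomology for $(g,n,r)=(0,4,2)$ \cite{Ar1}. Matsubara treats $(0,5,2)$ in \cite{Mb}, following a strategy of Arinkin which degenerates connections to Higgs bundles. We use the same degeneration. In characteristic $p$, the $p$-curvature gives a Hitchin map on moduli of connections \cite{LP}. It was compared with the usual Hitchin map by Groechenig \cite{Gr} and, in the parabolic case, by Shen \cite{Sh1}, \cite{Sh2}. These comparisons lead one to expect equality in \eqref{eq:BIKS}; see \cite[Remark 5.23]{BIKS} for the case without poles.

On the Higgs side, Frenkel and Teleman identified the cohomology of the structure sheaf with the differential forms on the Hitchin base, over $\mathbb C$ and without poles \cite{FT}. Matsushita's theorem gives the same answer for Lagrangian fibrations of complex manifolds \cite{Ms}, \cite{Sc}. For integral spectral curves the corresponding result is due to Arinkin \cite{Ar2}. We need a statement over the whole Hitchin base in every characteristic, and a large part of this paper is occupied by its proof (Theorem \ref{thm:higgs}). We show that the Hecke correspondence produces derivations of degree $-1$ of the cohomology ring, which force it to be an exterior algebra. Hecke modifications do not preserve stability, so we first show that the unstable locus does not contribute to the cohomology. This step uses the weight method of Teleman \cite{Te} and Halpern-Leistner \cite{HL}. Hecke operators and weight conditions on the full Higgs stack are also combined, for another purpose, by P\u{a}durariu and Toda \cite{PT}. Finally, the map \eqref{eq:intro} is assembled from the $p$-curvatures for all primes $p$.

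The paper is organized as follows.

Section \ref{sec:stacks} defines the moduli stacks of $t$-connections and proves that they are flat.

Section \ref{sec:unstable} compares their cohomology with that of the semistable loci.

Section \ref{sec:higgs} computes the cohomology of the moduli stacks of Higgs bundles.

Section \ref{sec:conn} contains the main theorem and its consequences. Two algebraic lemmas are proved in Section \ref{sec:app}.

\section{Moduli stacks of $t$-connections}\label{sec:stacks}

\subsection{Definition of the moduli stacks}

Let $R$ be a commutative ring, and let $X$ be a smooth projective curve over $R$ with geometrically connected fibers of genus $g$. The letter $k$ always denotes an algebraically closed field. Let
\[
D=D'+D'',\qquad D'=x_1+\cdots+x_{n'},
\]
be a relative effective Cartier divisor of degree $n\geq 1$. Here the $x_i$ are disjoint sections, and $D''$ is disjoint from $D'$ and need not be reduced. The setting of the introduction is $D''=0$. Fix integers $r\geq 1$ and $d$, and put
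\[
K_D=K_{X/R}(D),\qquad \ell=2g-2+n,\qquad N=r^2(g-1)+1+n\binom r2 .
\]
We assume throughout that $\ell>0$. Write $K_X$ for $K_{X/R}$, and set
\[
W=\bigoplus_{j=1}^rH^0(X,K_D^j),\qquad B_j=H^0(X,K_D^j(-D))=H^0(X,K_X\otimes K_D^{j-1}),
\]
\[
B=\bigoplus_{j=1}^rB_j,\qquad B^\circ=\bigoplus_{j=2}^rB_j .
\]
These are projective $R$-modules whose formation commutes with base change. We also regard them as affine spaces over $R$. By the Riemann--Roch theorem,
\begin{equation}\label{eq:ranks}
\rank B_1=g,\qquad \rank B=N,\qquad \rank W=N+rn-1=r^2\ell-N+1 .
\end{equation}
For a twisted endomorphism $\phi$ of a bundle of rank $r$, we write $\det(y-\phi)=y^r+\sum_j s_j(\phi)y^{r-j}$. For Higgs fields $\phi\colon E\to E\otimes K_D$, the $s_j$ define the Hitchin map to $W$.

Let $\cP$ be the smooth stack of quasi-parabolic bundles $(E,\bl)$. Thus $E$ is a vector bundle of rank $r$ and degree $d$, with full flags $E|_{x_i}=l^{(i)}_0\supset\cdots\supset l^{(i)}_r=0$ for $1\leq i\leq n'$.

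\begin{Def}
Let $\cX$ be the stack over $R[t]$ of triples $(E,\bl,\nabla)$, where $(E,\bl)\in\cP$ and $\nabla\colon E\to E\otimes K_D$ is a relative $t$-connection, that is,
\[
\nabla(fe)=f\nabla(e)+t\,e\otimes df,
\]
whose residue at each $x_i$ preserves the flag.
\end{Def}

The morphism $\cX\to\cP\times\mathbb A^1$ is affine and of finite presentation. The multiplicative monoid $\mathbb A^1$ acts on $\cX$ over $\cP$ by $(\nabla,t)\mapsto(c\nabla,ct)$. We call this action \emph{scaling}.

The residue at $x_i$ acts on $l^{(i)}_j/l^{(i)}_{j+1}$ by a scalar $\mu^{(i)}_j$, and $\nabla|_{D''}$ is $\cO_{D''}$-linear. So there is a morphism
\[
\pol=\big((\mu^{(i)}_j),(s_j(\nabla|_{D''}))\big)\colon\ \cX\longrightarrow Q:=R^{n'r}\oplus\bigoplus_{j=1}^rH^0(D'',K_D^j|_{D''}).
\]
The module $Q$ has rank $rn$, and the linear form $\varrho(\mu,\gamma)=\sum\mu^{(i)}_j-\res_{D''}\gamma_1$ on it is surjective. The residue theorem for $\det E$ gives $\varrho\circ\pol=-td$. Fix
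\[
\bnu=\big((\nu^{(i)}_j),(\gamma_j)\big)\in Q\quad\text{with}\quad\varrho(\bnu)=-d,
\]
and put $\bnu(t)=((t\nu^{(i)}_j),(t^j\gamma_j))$. Let $J=\Pic^d_{X/R}$, and let $\det\colon\cX\to J$ be the determinant morphism.

\begin{Def}\label{def:M}
Let $\cM\subset\cX$ be the zero locus of $\pol-\bnu(t)\colon\cX\to\ker\varrho$.

Suppose that $L$ is a line bundle of degree $d$ with a connection $\nabla_L\colon L\to L\otimes K_D$ whose polar part is $\sum_j\nu^{(i)}_j$ at $x_i$ and $-\gamma_1$ along $D''$. On the fiber of $\det\colon\cM\to J$ over $[L]$, the difference $\Tr\nabla-t\nabla_L$ is a morphism to $B_1$. Let $\cM(L)$ be its zero locus.
\end{Def}

Locally, $\cM$ is cut out in $\cX$ by $rn-1$ equations, and $\cM(L)$ is cut out in $\cM$ by $2g$ equations. Both are preserved by scaling. A subscript denotes the fiber over a value of $t$. Thus $\cM_1$ is the stack of connections with polar data $\bnu$. The stacks $\cM_0$ and $\cM(L)_0$ parametrize Higgs bundles, and their Hitchin maps take values in $B$ and $B^\circ$ respectively.

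Fix real weights $0=\alpha^{(i)}_0<\alpha^{(i)}_1<\cdots<\alpha^{(i)}_r<1$. The parabolic degree of a subbundle $F\subset E$ is
\begin{equation}\label{eq:pardeg}
\pdeg F=\deg F+\sum_{i=1}^{n'}\sum_{j=0}^{r-1}\big(\alpha^{(i)}_{j+1}-\alpha^{(i)}_j\big)\dim\ker\big(F|_{x_i}\to E|_{x_i}/l^{(i)}_j\big).
\end{equation}
An object is \emph{semistable} if $\pdeg F/\rank F\leq\pdeg E/r$ for all $\nabla$-invariant subbundles $0\neq F\subsetneq E$, and \emph{stable} if the inequalities are strict. The superscript $\sst$ denotes the semistable locus.

All these stacks have affine diagonal. On a quasi-compact one, we compute $\RG(\cO)$ by the \v Cech complex of a smooth affine cover. This complex carries the cup product and commutes with base change. Its terms are flat over the base ring if the stack is.

\subsection{Local equations}\label{subsec:local}

For $m\geq 1$, let $\cY=\cY(m)$ be the stack of triples $(E,\bl,\nabla)$ in which $\nabla\colon E\to E\otimes K_X(mD)$ is any $t$-connection. Let $\cE\subset\mathcal{E}nd(E)$ be the sheaf of endomorphisms preserving the flags, and put
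\[
\cF=\mathcal{E}nd(E)\otimes K_X(mD)\ \supset\ \cE\otimes K_D .
\]
Let $\cY^\circ\subset\cY$ be the open substack where $H^1(\cF)=0$. It is an affine space bundle over an open substack of $\cP\times\mathbb A^1$. So it is smooth over $R[t]$, with deformation complex $[\nabla,\cdot\,]\colon\cE\to\cF$. Any quasi-compact open substack of $\cX$ lies in $\cY^\circ$ for large $m$.

The spaces $H^0(\cF/(\cE\otimes K_D))$ form a vector bundle $\cV$ on $\cY^\circ$. The matrix of $\nabla$ in a local frame adapted to the flags gives a well-defined section of $\cV$, whose zero locus is $\cX\cap\cY^\circ$. The expected relative dimension of this zero locus is $\chi(\cE\otimes K_D)-\chi(\cE)=r^2\ell$.

\subsection{Dimension estimation and flatness}

The next lemma follows Laumon's analysis of the nilpotent cone \cite{La1}.

\begin{Lem}\label{lem:dim}
Let $R=k$, and let $Z\subset X$ be a reduced divisor of degree at most $n$. Consider the stack of Higgs bundles $\phi\colon E\to E\otimes K_D$ of rank $r$ with $\phi$-invariant full flags at the points of $Z$. Every fiber of its Hitchin map has dimension at most $N-1$. In particular, the stack has dimension at most $r^2\ell$.
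\end{Lem}

\begin{proof}
By scaling $\phi$ to zero and semicontinuity of the fiber dimension, it suffices to treat the fiber over $0$. In this proof, $\cE$ and $\cE^+$ denote the sheaves of endomorphisms which respectively preserve and strictly lower the flags over $Z$.

A nilpotent $\phi$ is a section of $\cE^+\otimes K_D$. The kernels of its powers form a filtration of $E$ by subbundles. Let $F_0\cE\subset\cE$ be the subsheaf preserving this filtration, and let $F_{-1}\cE^+\subset\cE^+$ be the subsheaf strictly lowering it. Fix the ranks and degrees of the subbundles, and their positions relative to the flags. Consider the stack of filtered bundles of this type with a section of $F_{-1}\cE^+\otimes K_D$. Its deformation complex is
\begin{equation}\label{eq:nilp}
[\phi,\cdot\,]\colon F_0\cE\longrightarrow F_{-1}\cE^+\otimes K_D .
\end{equation}
Restrict to the open substack where the filtration is the kernel filtration. These open substacks map representably to the nilpotent fiber, and their images cover it.

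At the generic point of $X$, the kernel of \eqref{eq:nilp} is the full centralizer of $\phi$. Its dimension is the sum of the squares of the ranks of the graded pieces, which equals $\rank F_0\cE-\rank F_{-1}\cE^+$. So \eqref{eq:nilp} is generically surjective, and its $\mathbb H^2$ vanishes. The dimension of the stack is therefore at most
\[
\dim\mathbb H^1-\dim\mathbb H^0=\chi(F_{-1}\cE^+\otimes K_D)-\chi(F_0\cE).
\]
The trace pairing identifies $(\cE/F_0\cE)^\vee$ with $F_{-1}\cE^+(Z)$. By Serre duality, the above number equals
\[
-\chi(\cE)+(n-\deg Z)\rank F_{-1}\cE^+\ \leq\ r^2(g-1)+n\binom r2=N-1 .
\]
The last assertion follows from \eqref{eq:ranks}.
\end{proof}

\begin{Prop}\label{prop:flat}
Let $R$ be Noetherian. The stacks $\cX$, $\cM$ and $\cM(L)$ are flat over $R[t]$. Their fibers are local complete intersections of pure dimension $r^2\ell$, $2N-1$ and $2N-2g-1$ respectively. On each fiber, the equations in Subsection \ref{subsec:local} and Definition \ref{def:M} form regular sequences.
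\end{Prop}

\begin{proof}
The three numbers are the expected dimensions. So it suffices to show that they bound the dimensions of the geometric fibers from above. By scaling and semicontinuity, we may take $t=0$.

For $\cX_0$ and $\cM_0$, apply Lemma \ref{lem:dim} with $Z=D'$ to the maps to $W$ and $B$. Now let $b\in B^\circ$, and let $\cM_{0,b}$ and $\cM(L)_{0,b}$ be the Hitchin fibers. The map $\Pic^0_X\to J$, $\xi\mapsto L\otimes\xi^r$, is finite and surjective. The tensor product identifies the pullback of $\cM_{0,b}\to J$ by this map with $\cM(L)_{0,b}\times\Pic^0_X$. Hence
\begin{equation}\label{eq:SLfiber}
\dim\cM(L)_{0,b}\leq N-g-1,
\end{equation}
and so $\dim\cM(L)_0\leq 2N-2g-1$.
\end{proof}

\section{Removing the unstable locus}\label{sec:unstable}

In this section $R$ is Noetherian.

\subsection{Harder--Narasimhan strata}

Every geometric point of $\cY$ has a Harder--Narasimhan filtration $0=F_0\subset F_1\subset\cdots\subset F_s=E$ by invariant subbundles. The quotients $G_a=F_a/F_{a-1}$, with the induced flags and weights, are semistable of strictly decreasing slopes. The \emph{type} $\tau$ of the filtration consists of the ranks and degrees of the $F_a$ and their positions relative to the flags. It determines a concave polygon with vertices $(\rank F_a,\pdeg F_a)$. Only finitely many types have their polygon below a given one.

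Call a finite nonempty set $\Sigma$ of types \emph{saturated} if, together with $\tau$, it contains every type whose polygon lies below that of $\tau$ and differs from it. Let $\cY_\Sigma$ be the locus of objects with type in $\Sigma$; we use the same notation for substacks of $\cY$. Let $\cS_\tau$ be the stack of objects of $\cY$ with an invariant filtration of type $\tau$ whose quotients are semistable. In families, we require that the filtration and the flag at $x_i$ can locally be split simultaneously.

The following facts are standard, and we include the argument.

\begin{Lem}\label{lem:HN}
For saturated $\Sigma$, the locus $\cY_\Sigma$ is open and quasi-compact. Every quasi-compact open substack of $\cY$ lies in some $\cY_\Sigma$. If the polygon of $\tau\in\Sigma$ is maximal, then $\cS_\tau\to\cY_\Sigma$ is representable, proper and injective on geometric points, and its image is the locus of type $\tau$.
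\end{Lem}

\begin{proof}
Let $\mathrm{Fl}_\tau\to\cY$ parametrize chains of invariant subsheaves with flat quotients, with the ranks and degrees prescribed by $\tau$, for which the kernels in \eqref{eq:pardeg} have at least the prescribed dimensions. It is closed in a product of relative Quot schemes, hence proper. Over a quasi-compact open substack the degrees of subsheaves are bounded above, so only finitely many $\mathrm{Fl}_\tau$ are nonempty there.

Saturating a subsheaf raises its degree by the colength. It lowers each kernel dimension at $x_i$ by at most the colength at $x_i$. For each $i$, the coefficients in \eqref{eq:pardeg} are positive with sum less than $1$. So the saturated chain has at least the prescribed parabolic degrees, with equality only if the chain consists of subbundles in the prescribed positions. Therefore, at a point of $\mathrm{Fl}_\tau$, either the Harder--Narasimhan polygon lies above that of $\tau$ and differs from it, or the chain is the Harder--Narasimhan filtration and has type $\tau$.

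It follows that the complement of $\cY_\Sigma$ is the locally finite union of the images of $\mathrm{Fl}_{\tau'}$ for $\tau'\notin\Sigma$, so it is closed. For maximal $\tau$, it also follows that the immersion $\cS_\tau\to\mathrm{Fl}_\tau|_{\cY_\Sigma}$ is surjective, hence closed.

It remains to prove quasi-compactness. Take a semistable object, and suppose that two consecutive slopes of the underlying vector bundle differ by more than $\deg K_X(mD)$. Then the corresponding subbundle is invariant, so the difference is at most $n'$. Hence the vector bundles underlying the objects of $\cY_\Sigma$ have bounded slopes, and they form a bounded family.
\end{proof}

\subsection{Vanishing of local cohomology}

\begin{Prop}\label{prop:window}
Let $\cZ$ be one of $\cX$, $\cM$ and $\cM(L)$, and let $\Sigma$ be saturated.
\begin{enumerate}
\item Let $R=k$, let $t\in k$, and let $U\subset J$ be open. Then the restriction map
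\[
H^*\big(\cZ_{t,\Sigma}\cap{\det}^{-1}U,\cO\big)\longrightarrow H^*\big(\cZ_t^\sst\cap{\det}^{-1}U,\cO\big)
\]
is bijective. Moreover, $H^*(\cZ_t,\det^*P)=H^*(\cZ_t^\sst,\det^*P)$ for every line bundle $P$ on $J$.
\item The maps $H^*(\cZ,\cO)\to H^*(\cZ_\Sigma,\cO)\to H^*(\cZ^\sst,\cO)$ are bijective. The same holds after base change of the stacks to any $R[t]$-algebra.
\end{enumerate}
\end{Prop}

\begin{proof}
The cohomology of the whole stack is the derived limit of the cohomology of an increasing sequence of the $\cZ_\Sigma$. So the first assertion of (1) implies the second, by the projection formula. It also implies (2), by Proposition \ref{prop:flat} and Lemma \ref{lem:fibers} applied to the cone of the restriction map of \v Cech complexes.

By the five lemma, bijectivity passes to the zero locus of a global function which is not a zero divisor. The assertion is local on $J$, and the point $[L]$ is locally cut out by $g$ equations. So, by Proposition \ref{prop:flat}, we may take $\cZ=\cX$. We now omit $t$ from the notation. By induction, it suffices to show that removing an unstable type $\tau\in\Sigma$ with maximal polygon does not change the cohomology.

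\emph{Step 1: a smooth stratum.}
Choose $m$ such that $\cX_\Sigma\subset\cY^\circ$. Let $\cS\subset\cS_\tau$ be the open substack where $\det E\in U$ and $\mathrm{gr}\,E=\bigoplus G_a$ lies in $\cY^\circ$. Let $\cY'$ be the complement of the image of $\cS_\tau\setminus\cS$ in $\cY^\circ_\Sigma\cap\det^{-1}U$. It is open by Lemma \ref{lem:HN}. It contains $\cX':=\cX_\Sigma\cap\det^{-1}U$, because $\mathrm{gr}\,E$ lies in $\cX_\Sigma$ whenever $E$ does.

Filtered quasi-parabolic bundles of type $\tau$ form a smooth stack. On $\cS$, the part of $\cF$ preserving the filtration has vanishing $H^1$. So $\cS$ is smooth. Write $\cE_{ab}\to\cF_{ab}$ for the summand of the deformation complex of $\mathrm{gr}\,E$ which consists of maps from $G_a$ to $G_b$. The quotient of the deformation complex of $\cY'$ by that of $\cS$ is a successive extension of these summands with $a<b$. They have $\mathbb H^0=0$ by semistability, and $\mathbb H^2=0$ by the definition of $\cS$. Thus $\cS\to\cY'$ is unramified. By Lemma \ref{lem:HN} it is a closed immersion.

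Let $\mathcal Q$ be its normal bundle. At a graded object, let $\mathbb G_m$ act on $G_a$ with weight $a$. The fiber of $\mathcal Q$ is a sum, over $a<b$, of spaces of weight $b-a$ and dimension $\chi(\cF_{ab})-\chi(\cE_{ab})$. The fiber of $\cV$ is a sum, over all $a$ and $b$, of spaces of weight $b-a$ and dimension $\chi(\cF_{ab})-\chi(\cE_{ab}\otimes K_D)$. So every weight of
\begin{equation}\label{eq:pieces}
(\mathrm{Sym}^e\mathcal Q^\vee)^\vee\otimes\det\mathcal Q\otimes\textstyle\bigwedge^j\cV^\vee|_{\cS}\qquad(e,j\geq 0)
\end{equation}
is at least
\[
\sum_{a<b}(b-a)\big(\chi(\cE_{ab}\otimes K_D)-\chi(\cE_{ab})\big)=\ell\sum_{a<b}(b-a)\rank G_a\rank G_b>0 .
\]

\emph{Step 2: bundles with positive weights have no cohomology.}
Let $\cG$ be a vector bundle on $\cS$ whose weights at all graded objects are positive. Put $\Theta=[\Spec k[z]/\mathbb G_m]$, where $z$ has weight $1$. The Rees module $\bigoplus_aF_az^a$, where $F_a=E$ for $a\geq s$, carries induced flags, filtration and $t$-connection. It defines a morphism $\rho\colon\Theta\times\cS\to\cS$ which is the identity over $z=1$.

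The pullback $\rho^*\cG$ is a finitely generated graded $\cO_\cS[z]$-module whose reduction modulo $z$ has positive weights. So its part of weight zero vanishes, and its derived direct image on $\cS$ is zero. The identity of $H^*(\cS,\cG)$ factors through $H^*(\Theta\times\cS,\rho^*\cG)=0$. Hence $H^*(\cS,\cG)=0$.

\emph{Step 3.}
The bundle $\bigwedge^j\cV^\vee$ on $\cY'$ has a single nonzero local cohomology sheaf along $\cS$. This sheaf has an exhaustive increasing filtration with graded pieces \eqref{eq:pieces}. Since $\cY'$ is quasi-compact, Step 2 gives $H^*_\cS(\cY',\bigwedge^j\cV^\vee)=0$. By Proposition \ref{prop:flat}, the Koszul complex $\bigwedge^\bullet\cV^\vee$ resolves $\cO_{\cX'}$. Therefore $H^*_\cS(\cY',\cO_{\cX'})=0$, as required.
\end{proof}

\section{Cohomology of the moduli stacks of Higgs bundles}\label{sec:higgs}

Throughout this section $R=k$, of any characteristic. Let $\cN^d$ be the stack of Higgs bundles $\phi\colon E\to E\otimes K_D$ of rank $r$ and degree $d$, without flags. It is the stack $\cX_0$ for the choice $D''=D$, so the preceding results apply to it. Fix a basis $u_1,\ldots,u_N$ of $B^\vee$ which is a union of bases of the $B_j^\vee$, with $u_1,\ldots,u_g\in B_1^\vee$.

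\subsection{Classes of degree one}\label{subsec:classes}

Let $(E,\phi)$ be a family of Higgs bundles over a stack $\cT$. Put $q_j(y)=y^{j-1}+s_1(\phi)y^{j-2}+\cdots+s_{j-1}(\phi)$. The adjugate of $y-\phi$ is
\begin{equation}\label{eq:adj}
\mathrm{adj}(y-\phi)=\sum_{j=1}^rq_j(\phi)\,y^{r-j}.
\end{equation}
Frames of $E$ on a smooth cover of $X\times\cT$ give local connections $d_\lambda$ in the direction of $X$. The differences $d_\lambda-d_\mu$ represent the relative Atiyah class of $E$. Define
\[
\kappa_j(E)=\big[\Tr\big(q_j(\phi)(d_\lambda-d_\mu)\big)\big]\in H^1(X\times\cT,K_X\otimes K_D^{j-1}).
\]
One of its two K\"unneth components lies in $B_j\otimes H^1(\cT,\cO)$. Contracting this component with $u_a\in B_j^\vee$, we get classes
\[
v_1,\ldots,v_N\in H^1(\cT,\cO),
\]
which are compatible with pullback.

\subsection{The Hecke correspondence}

\begin{Lem}\label{lem:eigen}
Let $\cT$ be a Cohen--Macaulay stack of pure dimension, locally of finite type over $k$. Let $\psi\colon V\to V\otimes M$ be an endomorphism of a vector bundle, twisted by a line bundle $M$. Let $\cT'$ be the hypersurface $\det(\eta-\psi)=0$ in the total space of $M$. Let $\cT''$ be the stack of rank one quotients of $V$ with $\psi$-invariant kernel, and let $f\colon\cT''\to\cT'$ record the eigenvalue.

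If $\dim\cT''\leq\dim\cT$, then $\cT''$ is Cohen--Macaulay of pure dimension $\dim\cT$, and $\mathbf Rf_*\cO_{\cT''}=\cO_{\cT'}$. The same holds for invariant line subbundles.
\end{Lem}

\begin{proof}
The question is local, so let $V=\cO^m$ and $M=\cO$. Then $\cT''$ is defined in $\mathbb P^{m-1}\times\mathbb A^1\times\cT$ by the $m$ equations $\xi\cdot(\eta-\psi)=0$. By the assumption, they form a regular sequence. The terms of their Koszul complex are sums of $\cO(-j)$ for $0\leq j\leq m$. Only $j=0$ and $j=m$ contribute to the direct image on $\mathbb A^1\times\cT$. So the direct image is a complex $\cO\xrightarrow{\ h\ }\cO$ in degrees $-1$ and $0$.

This complex is the pullback, by $\eta-\psi$, of the analogous complex on the space of all $m\times m$ matrices. In that universal case the zero locus is a vector bundle over $\mathbb P^{m-1}$. So there $\cO/(h)$ is reduced and supported on the singular matrices, and $h$ is the determinant up to a unit. The last assertion follows by duality.
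\end{proof}

Let $\cC\to X\times W$ be the universal spectral curve, with tautological section $\eta$ of $K_D$. The direct image of $\cO_\cC$ is $\bigoplus_{i=0}^{r-1}K_D^{-i}\eta^i\otimes k[W]$. As $\ell>0$,
\[
H^0(\cC,\cO)=k[W],\qquad H^1(\cC,\cO)=k[W]\otimes\bigoplus_{i=0}^{r-1}H^1(X,K_D^{-i}),
\]
and the higher cohomology vanishes. Serre duality gives $H^1(X,K_D^{-i})=B_{i+1}^\vee$.

Let $\cH$ be the stack of inclusions $E_-\subset E_+$ of Higgs bundles of degrees $d-1$ and $d$. In a family, $E_+/E_-$ is required to be a line bundle on the graph $\Gamma$ of a point $x$ of $X$. The point $x$ and the eigenvalue of $\phi$ on $E_+/E_-$ define a morphism $\cH\to\cC$. Thus we have morphisms over $\cC$
\[
\cN^{d-1}\times_W\cC\ \xleftarrow{\ \pi_-\ }\ \cH\ \xrightarrow{\ \pi_+\ }\ \cN^{d}\times_W\cC .
\]

\begin{Lem}\label{lem:hecke}
We have $\mathbf R\pi_{\pm*}\cO_\cH=\cO$.
\end{Lem}

\begin{proof}
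Over $\cN^d\times X$, the stack $\cH$ parametrizes rank one quotients of $E_+|_\Gamma$ with invariant kernel. Over $\cN^{d-1}\times X$, it parametrizes invariant lines in $E_-(\Gamma)|_\Gamma$. Both bases are Cohen--Macaulay of pure dimension $r^2\ell+1$. An invariant hyperplane extends to an invariant full flag, so Lemma \ref{lem:dim} with $Z=x$ gives $\dim\cH\leq r^2\ell+1$. Here we use $n\geq 1$. Now apply Lemma \ref{lem:eigen}.
\end{proof}

\begin{Lem}\label{lem:omega}
There is a basis $\omega_1,\ldots,\omega_N$ of the $k[W]$-module $H^1(\cC,\cO)$ such that $\pi_-^*v_a=\pi_+^*v_a+\omega_a$ in $H^1(\cH,\cO)$.
\end{Lem}

\begin{proof}
Locally on $X\times\cH$, choose a frame $(e_1,\ldots,e_r)$ of $E_+$ and an equation $z_\lambda$ of $\Gamma$ such that $(z_\lambda e_1,e_2,\ldots,e_r)$ is a frame of $E_-$. Let $d^\pm_\lambda$ be the associated connections. Then
\[
\Tr\big(q_j(\phi)(d^+_\lambda-d^-_\lambda)\big)=q_j(\phi)_{11}\,\frac{dz_\lambda}{z_\lambda}.
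\]
The coboundary of this $0$-cochain represents $\kappa_j(E_-)-\kappa_j(E_+)$. Along $\Gamma$, the field $\phi$ preserves the span of $e_2,\ldots,e_r$ and acts on the quotient by $\eta$. So the residue of the cochain is $q_j(\eta)$. Consequently $\kappa_j(E_-)-\kappa_j(E_+)$ is the pullback of $\partial(q_j(\eta))$, where $\partial$ is the connecting map of the sequence
\[
0\to K_X\otimes K_D^{j-1}\to K_X\otimes K_D^{j-1}(\Gamma)\to K_D^{j-1}|_\Gamma\to0
\]
on $X\times\cC$. For $u_a\in B_j^\vee$, define $\omega_a$ by contracting $\partial(q_j(\eta))$ with $u_a$, as in Subsection \ref{subsec:classes}. This gives the required equality.

The direct image of the sequence on $X\times X\times W$ is the sum, over $0\leq i<r$, of the pullbacks of the sequences
\[
0\to(K_X\otimes K_D^{j-1})\boxtimes K_D^{-i}\to\big((K_X\otimes K_D^{j-1})\boxtimes K_D^{-i}\big)(\Delta)\to K_D^{j-1-i}\to0,
\]
where $\Delta$ is the diagonal. The $i$-th component of $q_j(\eta)$ is $0$ for $i>j-1$, and it is $1$ for $i=j-1$.

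For $i=j-1$, the component of $\partial(1)$ in $B_j\otimes H^1(X,K_D^{1-j})$ is the tensor of Serre duality, up to sign. Indeed, its value at $x\in X$ is the class of a simple principal part at $x$, and this class is Serre dual to evaluation at $x$. So the $\omega_a$ are obtained from the $u_a$ by a triangular matrix over $k[W]$ with diagonal entries $\pm1$.
\end{proof}

\begin{Prop}\label{prop:N}
The ring $H^*(\cN^d,\cO)$ is the exterior algebra over $k[W]$ on $v_1,\ldots,v_N$. If $P\in\Pic^0(J)$ is nontrivial, then $H^*(\cN^d,\det^*P)=0$.
\end{Prop}

\begin{proof}
Put $V_d=H^*(\cN^d,\cO)$. By the K\"unneth formula,
\[
H^*(\cN^d\times_W\cC,\cO)=V_d\oplus\bigoplus_{a=1}^N\omega_aV_d,\qquad\omega_a\omega_b=0 .
\]
By Lemma \ref{lem:hecke}, $T=(\pi_+^*)^{-1}\pi_-^*$ is an isomorphism of graded $H^*(\cC,\cO)$-algebras. Modulo the $\omega_a$, it gives an isomorphism $V_{d-1}\cong V_d$ of $k[W]$-algebras, which preserves the $v_a$ by Lemma \ref{lem:omega}. Identify all the $V_d$ with one ring $V$ in this way, and write
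\[
T(w)=w+\sum_a\omega_a\,\iota_a(w)\qquad(w\in V).
\]
Since $T$ is multiplicative, each $\iota_a$ is a graded derivation of degree $-1$. Lemma \ref{lem:omega} says that $\iota_a(v_b)=\delta_{ab}$. By Lemma \ref{lem:exterior}, it remains to show that $V^i=0$ for $i>N$ and that $V^0=k[W]$.

For this we may take $d$ prime to $r$. By Proposition \ref{prop:window}, $V$ is the cohomology of the semistable locus. This locus is a $\mathbb G_m$-gerbe over the moduli scheme $M$ of stable Higgs bundles, so $V=H^*(M,\cO)$. By Nitsure's theorem, valid in any characteristic, the Hitchin map $M\to W$ is proper \cite{Ni}. Its fibers have dimension at most $N$ by Lemma \ref{lem:dim}. So $V^i=0$ for $i>N$.

The scheme $M$ is Cohen--Macaulay of pure dimension $\dim W+N$, so the Hitchin map is flat. Hence $V^0$ is a finite torsion-free $k[W]$-algebra. The characteristic polynomials with factors of positive degrees $r_1$ and $r_2=r-r_1$ form a locus of dimension at most $\dim W-r_1r_2\ell$. So some spectral curve $\cC_b$ is integral. The compactified Jacobian of an integral curve on a smooth surface is integral \cite{AIK}. By the Cayley--Hamilton theorem, $M_b$ is a closed subscheme of the compactified Jacobian of $\cC_b$ with the same points, so the two coincide. Thus $H^0(M_b,\cO)=k$, and $V^0$ has generic rank one. As $k[W]$ is normal, $V^0=k[W]$.

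Now let $\xi=\cO_X(\sum m_iy_i)$ be a line bundle of degree zero. On every $\Pic^d_X$ there is a line bundle $P_\xi$ whose fiber at $[F]$ is $\bigotimes(F|_{y_i})^{m_i}$. All elements of $\Pic^0(J)$ arise in this way. Write $P_\xi$ also for its pullback by $\det$. Since $\det E_+=(\det E_-)(\Gamma)$, we have $\pi_+^*P_\xi\cong\pi_-^*P_\xi\otimes x^*\xi$ on $\cH$. Lemma \ref{lem:hecke} gives
\[
H^*(\cN^d,P_\xi)\otimes\bigoplus_{i=0}^{r-1}H^*(X,K_D^{-i})\ \cong\ H^*(\cN^{d-1},P_\xi)\otimes\bigoplus_{i=0}^{r-1}H^*(X,\xi\otimes K_D^{-i}).
\]
If $\xi$ is nontrivial, the last factor lies in degree one. Suppose that $e$ is the least integer such that $H^e(\cN^d,P_\xi)\neq0$ for some $d$. For this $d$, the left side is nonzero in degree $e$ and the right side is zero in degree $e$. This contradiction proves the second assertion.
\end{proof}

\subsection{Flags, polar parts and determinants}

\begin{Thm}\label{thm:higgs}
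The ring $H^*(\cM_0^\sst,\cO)$ is the exterior algebra over $k[B]$ on $v_1,\ldots,v_N$. The ring $H^*(\cM(L)_0^\sst,\cO)$ is the exterior algebra over $k[B^\circ]$ on $v_{g+1},\ldots,v_N$.
\end{Thm}

\begin{proof}
The stack $\cX_0$ is built from $\cN^d$ by choosing, one at a time, the invariant hyperplanes $l^{(i)}_{j+1}\subset l^{(i)}_j$. Since $\cX_0$ surjects onto each intermediate stack, these have dimension at most $r^2\ell$. So Lemma \ref{lem:eigen} applies at each step. On cohomology, each step adjoins a root $\mu^{(i)}_j$ of the characteristic polynomial of the residue on $l^{(i)}_j$. Hence, for $P\in\Pic^0(J)$,
\[
H^*(\cX_0,{\det}^*P)=H^*(\cN^d,{\det}^*P)\otimes_{k[W]}k[\widetilde W].
\]
Here $\widetilde W\to W$ is the finite flat cover parametrizing ordered factorizations of the characteristic polynomials at the points $x_i$.

The map $\pol$ factors through a map $\widetilde W\to\ker\varrho$ whose zero fiber is $B$. The scheme $\widetilde W$ is Cohen--Macaulay. So, by \eqref{eq:ranks}, the $rn-1$ coordinates of $\ker\varrho$ form a regular sequence in $k[\widetilde W]$. They also form a regular sequence on $\cX_0$, by Proposition \ref{prop:flat}. Dividing by them one at a time and using Propositions \ref{prop:N} and \ref{prop:window}, we get the first assertion. We also get
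\begin{equation}\label{eq:twisted}
H^*(\cM_0^\sst,{\det}^*P)=0\quad\text{for nontrivial }P\in\Pic^0(J).
\end{equation}

Let $\Lambda\subset H^*(\cM_0^\sst,\cO)$ be the exterior algebra over $k[B]$ on $v_{g+1},\ldots,v_N$. Regard it as a complex with zero differential. The inclusion defines a morphism
\[
\Psi\colon\Lambda\otimes_k\cO_J\longrightarrow\mathbf R{\det}_*\cO_{\cM_0^\sst}.
\]
We claim that $\RG(J,\Psi\otimes P)$ is an isomorphism for all $P\in\Pic^0(J)$. For nontrivial $P$, both sides vanish, by \eqref{eq:twisted}. For trivial $P$, note that $\kappa_1(E)$ is the relative Atiyah class of $\det E$. So $v_1,\ldots,v_g$ are pulled back from $H^1(J,\cO)$. They are linearly independent, so they come from a basis. Since $H^*(J,\cO)=\bigwedge H^1(J,\cO)$, the claim follows from the first assertion.

The claim also holds over every algebraically closed extension of $k$. Thus all derived geometric fibers of the Fourier--Mukai transform of the cone of $\Psi$ vanish. By Lemma \ref{lem:fibers}, the transform is zero. The Fourier--Mukai transform is an equivalence of quasi-coherent derived categories \cite{Mu}, so $\Psi$ is an isomorphism.

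Take an affine neighborhood $U\subset J$ of $[L]$ on which this point is cut out by $g$ equations. We have shown that $H^*(\cM_0^\sst\cap\det^{-1}U,\cO)=\Lambda\otimes k[U]$. The $g$ equations, together with $u_1,\ldots,u_g$, form a regular sequence on this module. They also form a regular sequence on the stack, and they cut out $\cM(L)_0^\sst$. This proves the second assertion.
\end{proof}

\section{Cohomology of the moduli stacks of connections}\label{sec:conn}

Assume that the $R$-modules $B_j$ are free, and choose $u_1,\ldots,u_N$ as in Section \ref{sec:higgs}. Give $u_a\in B_j^\vee$ the weight $w_a=j$, and give $t$ the weight $1$. We treat the two cases
\begin{equation}\label{eq:cases}
\cZ=\cM,\quad I=\{1,\ldots,N\}\qquad\text{and}\qquad\cZ=\cM(L),\quad I=\{g+1,\ldots,N\}
\end{equation}
together. Put $A=R[u_a:a\in I]$. So $A$ is $R[B]$ in the first case and $R[B^\circ]$ in the second.

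In the next two subsections, $R$ is a smooth $\mathbb Z$-algebra. Pull back a smooth affine cover of $[\cZ^\sst/\mathbb G_m]$ to $\cZ^\sst$, and let $(C,\delta)$ be the resulting \v Cech complex. It is a complex of flat $R[t]$-modules, graded by weight. The quotient $\overline C=C/tC$ computes $\RG(\cZ_0^\sst,\cO)$.

\subsection{The first order deformation}

Let $\beta\colon H^0(\overline C)\to H^1(\overline C)$ be the connecting map of the sequence $0\to\overline C\xrightarrow{\,t\,}C/t^2C\to\overline C\to0$. It is an $R$-linear derivation.

\begin{Prop}\label{prop:first}
The $A$-module $H^*(\overline C)$ is free on the products $\beta(u_{a_1})\cdots\beta(u_{a_i})$ with $a_1<\cdots<a_i$ in $I$. In particular, it has no $\mathbb Z$-torsion.
\end{Prop}

\begin{proof}
Cocycles for these products define a morphism to $\overline C$ from a free $A$-module with zero differential. By Lemma \ref{lem:fibers}, it suffices to prove that it is a quasi-isomorphism after every base change $R\to k$. By Theorem \ref{thm:higgs}, it is enough to show that $\beta(u_a)=-v_a$ over $k$.

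Work on $X\times\cZ^\sst$ modulo $t^2$. Using local frames, write $\nabla=t\,d_\lambda+\Phi_\lambda$. Then $\Phi_\lambda$ lifts the Higgs field $\phi$, and $\Phi_\mu=\Phi_\lambda+t(d_\lambda-d_\mu)$. Differentiating the determinant and using \eqref{eq:adj}, we get
\begin{equation}\label{eq:diff}
s_j(\Phi_\mu)-s_j(\Phi_\lambda)=-t\Tr\big(q_j(\phi)(d_\lambda-d_\mu)\big).
\end{equation}
By the definition of $\cM$, the restriction $s_j(\Phi_\lambda)|_D$ is $t^j$ times a fixed section $\epsilon_j$ of $K_D^j|_D$.

For $j\geq2$ this restriction vanishes. So the $s_j(\Phi_\lambda)$ are local sections of $K_D^j(-D)$ lifting $s_j(\phi)$. By \eqref{eq:diff}, the connecting map for $K_D^j(-D)$ sends $s_j(\phi)$ to $-\kappa_j(E)$. For $j=1$, choose local extensions $\tilde\epsilon_\lambda$ of $\epsilon_1$ on an open cover of $X$, and use the lifts $s_1(\Phi_\lambda)-t\tilde\epsilon_\lambda$. The result differs from $-\kappa_1(E)$ by a class pulled back from $H^1(X,K_X)$. Such a class has no component in $B_1\otimes H^1(\overline C)$.

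Let $(e_a)$ be the basis of $B$ dual to $(u_a)$. Then $s_j(\phi)=\sum_{w_a=j}e_a\otimes u_a$, and the connecting map sends it to $\sum_{w_a=j}e_a\otimes\beta(u_a)$. Hence $\beta(u_a)=-v_a$.
\end{proof}

\subsection{Cochains from the $p$-curvature}

\begin{Lem}\label{lem:pcurv}
For every prime $p$ and every $a\in I$, there is a function $h_{a,p}\in H^0(C/pC)$ of weight $pw_a$ which is congruent to $u_a^p$ modulo $t$. It is a linear function of the characteristic polynomial of the $p$-curvature.
\end{Lem}

\begin{proof}
Work over $R/pR$. The sheaf $K_D^{-1}$ of vector fields vanishing on $D$ is closed under $p$-th powers. The $p$-curvature $\psi(\partial)=\nabla_\partial^{\,p}-t^{p-1}\nabla_{\partial^p}$ is an $\cO$-linear endomorphism which depends $p$-linearly on $\partial\in K_D^{-1}$ \cite{LP}. So $\psi$ is a section of $\mathcal{E}nd(E)\otimes K_D^p$. It has weight $p$, and it equals $\phi^p$ modulo $t$. Therefore, for $j=w_a$,
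\[
s_j(\psi)\equiv s_j(\phi)^p=\sum_{w_b=j}e_b^p\otimes u_b^p\pmod t .
\]
The sections $e_b^p$ of the projective module $H^0(X,K_D^{pj})$ are linearly independent on every geometric fiber. So there is a linear form on this module with value $\delta_{ab}$ on $e_b^p$. Let $h_{a,p}$ be its value on $s_j(\psi)$.
\end{proof}

\begin{Lem}\label{lem:cochains}
For $a\in I$ and $m\geq1$, there are a cochain $f_{a,m}\in C^0$ of weight $mw_a$ and a cocycle $\theta_{a,m}\in C^1$ of weight $mw_a-1$ such that
\begin{enumerate}
\item $f_{a,m}\equiv u_a^m$ modulo $t$, and $\delta f_{a,m}=mt\,\theta_{a,m}$;
\item the class of $\theta_{a,m}$ in $H^1(\overline C)$ is $u_a^{m-1}\beta(u_a)$;
\item $f_{a,m}\equiv h_{a,p}^{m/p}$ modulo $p$, for every prime $p$ dividing $m$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $f_{a,1}$ be any homogeneous lift of $u_a$. Lift $h_{a,p}$ to a homogeneous element $\tilde h_p\in f_{a,1}^p+tC^0$. For $m=\prod p^{e_p}>1$, choose integers $c_p$ divisible by $m/p^{e_p}$ with $\sum c_p=1$, and put
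\[
f_{a,m}=\sum_{p\mid m}c_p\,\tilde h_p^{\,m/p}.
\]
This is congruent to $u_a^m$ modulo $t$, and it satisfies (3).

The map $\delta\colon C^0\to C^1$ is the difference of two ring homomorphisms, which agree on $\tilde h_p$ modulo $p$. So they agree on $\tilde h_p^{m/p}$ modulo $p^{e_p}$. Hence $\delta f_{a,m}\in mC^1\cap tC^1$. This intersection equals $mtC^1$, because $\overline C^1$ has no $\mathbb Z$-torsion. Define $\theta_{a,m}$ by (1). It is a cocycle, because $mt$ is not a zero divisor on $C^2$.

In $H^1(\overline C)$ we have $m[\theta_{a,m}]=\beta(u_a^m)=m\,u_a^{m-1}\beta(u_a)$. By Proposition \ref{prop:first} we may cancel $m$, which gives (2).
\end{proof}

\subsection{Comparison with the de Rham complex}

\begin{Thm}\label{thm:main}
Let $R$ be any commutative ring. Let $X$, $D$, $r$, $d$, $\bnu$, $\bal$ and, in the case of fixed determinant, $(L,\nabla_L)$ be as in Section \ref{sec:stacks}. Assume that the $R$-modules $B_j$ are free, which always holds Zariski locally on $\Spec R$. Then there are isomorphisms
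\begin{align*}
\RG(\cM_1,\cO)&\cong\RG(\cM_1^\sst,\cO)\cong\big(\Omega^\bullet_{R[B]/R},\,d\big),\\
\RG(\cM(L)_1,\cO)&\cong\RG(\cM(L)_1^\sst,\cO)\cong\big(\Omega^\bullet_{R[B^\circ]/R},\,d\big)
\end{align*}
in the derived category of $R$-modules.
\end{Thm}

\begin{proof}
First let $R$ be smooth over $\mathbb Z$. Give $du_a$ the weight $w_a-1\geq0$. Let $\mathcal K_a$ be the complex
\[
R[t,u_a]\xrightarrow{\ t\,d\ }R[t,u_a]\,du_a .
\]
By Lemma \ref{lem:cochains}(1), the rules
\[
1\longmapsto1,\qquad u_a^m\longmapsto f_{a,m},\qquad u_a^{m-1}du_a\longmapsto\theta_{a,m}
\]
define an $R[t]$-linear morphism of complexes $\mathcal K_a\to C$. Taking the cup product of these morphisms in the order of $I$, we get a weight-preserving morphism
\[
\Xi\colon\ \big(\Omega^\bullet_{A/R}[t],\,t\,d\big)=\bigotimes_{a\in I}\mathcal K_a\longrightarrow C .
\]
By Lemma \ref{lem:cochains} and Proposition \ref{prop:first}, $\Xi$ is a quasi-isomorphism modulo $t$. So $t$ acts bijectively on the cohomology of its cone.

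We claim that $H^*(C)$ has no negative weights. Choose a quasi-compact open substack $\mathcal U\subset\cP$ containing the image of $\cZ^\sst$, and let $\cZ_{\mathcal U}$ be its inverse image in $\cZ$. The morphism $\cZ_{\mathcal U}\to\mathcal U$ is affine, and the action of $\mathbb G_m$ extends to the monoid $\mathbb A^1$ over $\mathcal U$. So $H^*(\cZ_{\mathcal U},\cO)$ has no negative weights. We have $\cZ^\sst\subset\cZ_{\mathcal U}\subset\cZ_\Sigma$ for some saturated $\Sigma$. By Proposition \ref{prop:window}(2), the map $H^*(\cZ_{\mathcal U},\cO)\to H^*(C)$ is surjective. This proves the claim.

Thus the cohomology of the cone has no negative weights, while $t$ acts on it bijectively and raises weights by one. So the cone is acyclic. It is a complex of flat modules over the regular ring $R[t]$. By Lemma \ref{lem:fibers}, $\Xi$ remains a quasi-isomorphism after any base change. Putting $t=1$ and using Proposition \ref{prop:window}(2), we obtain the theorem for $R$ and for every base change of the data.

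It remains to show that, over any ring $R$, the data are obtained by base change from a smooth $\mathbb Z$-algebra. Use a high power of $K_D$ to embed $X$ in some $\mathbb P^s_R$ with $H^1(\cO_X(1))=0$. Such embedded curves have unobstructed deformations, so they are parametrized by a smooth open subscheme of a Hilbert scheme over $\mathbb Z$. The choices of the $x_i$, of $D''$, of $\bnu$ and of bases of the $B_j$ are parametrized by a smooth quasi-projective scheme over it. For fixed determinant, write $L$ as a quotient of a sum of copies of $\cO_X(-e)$, with $H^1(L(e))=0$. Such quotients form a smooth open subscheme of a relative Quot scheme, and the choices of $\nabla_L$ form a torsor under $B_1$.

So the data come from an $R$-point of a smooth quasi-projective $\mathbb Z$-scheme $S$. By Jouanolou's lemma \cite{Jo}, there is a torsor $S'\to S$ under a vector bundle with $S'$ affine. The $R$-point lifts to $S'$, because $\Spec R$ is affine. This completes the proof.
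\end{proof}

\begin{Rem}
The isomorphisms with the de Rham complexes depend on choices, and we do not claim that they are multiplicative. For an example in mixed characteristic, take $X=\mathbb P^1_{\mathbb Z}$, $D=0+1+\infty$ and $r=3$, with any integer exponents. Then $N=1$, so
\[
H^0(\cM_1^\sst,\cO)=\mathbb Z,\qquad H^1(\cM_1^\sst,\cO)\cong\bigoplus_{m\geq2}\mathbb Z/m\mathbb Z .
\]
\end{Rem}

\subsection{Global algebraic functions}

From now on $R=k$. We keep the notation of \eqref{eq:cases}.

\begin{Cor}\label{cor:field}
For all $\bnu$ and $\bal$ the following statements hold.
\begin{enumerate}
\item If $k$ has characteristic zero, then $H^0(\cZ_1^\sst,\cO)=k$, and $H^i(\cZ_1^\sst,\cO)=0$ for $i>0$.
\item If $k$ has characteristic $p>0$, then $H^0(\cZ_1^\sst,\cO)$ is the polynomial ring on the invariants $h_{a,p}$, $a\in I$, of the $p$-curvature. The module $H^i(\cZ_1^\sst,\cO)$ is free of rank $\binom{|I|}{i}$ over this ring.
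\end{enumerate}
\end{Cor}

\begin{proof}
Part (1) follows from Theorem \ref{thm:main} and the Poincar\'e lemma for a polynomial ring.

For (2), take the base change of $\Xi$ to $k[t]$. By Lemma \ref{lem:cochains}(3), it sends $u_a^{pe}$ to $h_{a,p}^e$. Modify each $\mathcal K_a\to C$ by sending $u_a^{pe-1}du_a$ to $h_{a,p}^{e-1}\theta_{a,p}$ for $e\geq1$. This is still a morphism of complexes, because $d(u_a^{pe})=0$. By Lemma \ref{lem:cochains}(2), the induced map on cohomology modulo $t$ is unchanged. So the weight argument in the proof of Theorem \ref{thm:main} shows that the modified $\Xi$ is a quasi-isomorphism. It remains one at $t=1$.

The de Rham cohomology of $A$ has the basis $\prod_{a\in I}u_a^{pe_a}\prod_{a\in I'}u_a^{p-1}du_a$, where $e_a\geq0$ and $I'\subset I$. Hence the classes $\prod_{a\in I}h_{a,p}^{e_a}\prod_{a\in I'}[\theta_{a,p}]$ form a basis of $H^*(\cZ_1^\sst,\cO)$ over $k$.
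\end{proof}

Finally, let $D''=0$ and $r\geq2$. Stable objects have only scalar automorphisms. So the stable loci of $\cM_1$ and $\cM(L)_1$ are $\mathbb G_m$-gerbes over their moduli spaces $\MPC(\bnu)$ and $\MPC(\bnu,\nabla_L)$. Passing to the moduli space does not change the cohomology of $\cO$.

\begin{Cor}\label{cor:space}
Let $k$ be an algebraically closed field of any characteristic.
\begin{enumerate}
\item Suppose that every semistable connection with exponents $\bnu$ is stable, as is the case if $\bnu$ or $\bal$ is generic. Then all of Corollary \ref{cor:field} holds for $\MPC(\bnu)$ and $\MPC(\bnu,\nabla_L)$.
\item Suppose that $(r-1)(2g-2+n)\geq3$. Then the assertions on $H^0$ in Corollary \ref{cor:field} hold for these moduli spaces, for all $\bnu$ and $\bal$.
\end{enumerate}
In either case,
\[
\mathrm{tr.deg}_k\,\Gamma\big(\MPC(\bnu,\nabla_L),\cO\big)=
\begin{cases}
0&\text{if }\operatorname{char}k=0,\\
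(r^2-1)(g-1)+nr(r-1)/2&\text{if }\operatorname{char}k>0.
\end{cases}
\]
\end{Cor}

\begin{proof}
Only (2) needs a proof. The stack $\cZ_1^\sst$ is Cohen--Macaulay of pure dimension $2|I|-1$. So it suffices to show that the strictly semistable locus has codimension at least two.

For $0<r_1<r$ and $d_1\in\mathbb Z$, let $\mathcal R\subset\cZ$ be the locus of objects with an invariant subsheaf of rank $r_1$ and degree $d_1$. It is closed by the properness of Quot schemes, and it is preserved by scaling. Hence $\dim\mathcal R_1\leq\dim\mathcal R_0$. Finitely many of these loci cover the strictly semistable locus.

At a point of $\mathcal R_0$, the characteristic polynomial has factors of degrees $r_1$ and $r_2=r-r_1$. Since $D$ is reduced, they belong to the spaces $B$ for these ranks. Writing $N(r)=r(g-1)+1+\ell\binom r2$ for the dimension of $B$ in rank $r$, we have
\[
N(r)-N(r_1)-N(r_2)=r_1r_2\ell-1\geq(r-1)\ell-1\geq2 .
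\]
For fixed determinant, the vanishing of the trace lowers both $N(r)$ and $N(r_1)+N(r_2)$ by $g$. So in both cases the image of $\mathcal R_0$ under the Hitchin map has dimension at most $|I|-2$. The fibers have dimension at most $|I|-1$, by Lemma \ref{lem:dim} and \eqref{eq:SLfiber}. Thus $\dim\mathcal R_1\leq2|I|-3$.
\end{proof}

\begin{Rem}
Only six triples $(g,n,r)$ with $\ell>0$ fail the inequality in (2). They are $(0,3,2)$, $(0,3,3)$, $(0,4,2)$, $(1,1,2)$, $(1,1,3)$ and $(1,2,2)$, and all are excluded in \cite{BIKS}. If strictly semistable connections exist in these cases, our results describe the semistable stack, but we make no assertion about the stable locus.
\end{Rem}

\begin{Rem}
The inequality in \cite[Theorem 5.22]{BIKS} is printed for $\MPC(\bnu)$, and its proof concerns $\MPC(\bnu,\nabla_L)$. We have quoted it in the latter form. Corollary \ref{cor:space} shows that the determinant must indeed be fixed: in positive characteristic, the transcendence degree for $\MPC(\bnu)$ is larger by $g$.
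\end{Rem}

\section{Appendix}\label{sec:app}

The first lemma is well known.

\begin{Lem}\label{lem:fibers}
Let $C$ be a complex of flat modules over a Noetherian ring $R$. Assume one of the following:
\begin{enumerate}
\item $C\otimes_Rk$ is acyclic for every homomorphism from $R$ to an algebraically closed field $k$;
\item $C$ is acyclic, and $R$ is regular of finite dimension.
\end{enumerate}
Then $C\otimes_RM$ is acyclic for every $R$-module $M$.
\end{Lem}

\begin{proof}
In case (2), use induction on the length of a projective resolution of $M$. In case (1), it suffices to treat cyclic modules. Suppose that $\mathfrak a$ is maximal among the ideals for which $C/\mathfrak aC$ is not acyclic. For $f\notin\mathfrak a$, consider the exact sequence
\[
0\to R/(\mathfrak a:f)\xrightarrow{\ f\ }R/\mathfrak a\to R/(\mathfrak a,f)\to0 .
\]
It shows that $(\mathfrak a:f)=\mathfrak a$, and that $f$ acts bijectively on $H^*(C/\mathfrak aC)$. So $\mathfrak a$ is prime, and $H^*(C/\mathfrak aC)$ is the cohomology of the fiber of $C$ at $\mathfrak a$. This is zero, a contradiction.
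\end{proof}

\begin{Lem}\label{lem:exterior}
Let $V=V^0\oplus\cdots\oplus V^N$ be a graded ring in which $xy=(-1)^{\deg x\deg y}yx$. Let $v_1,\ldots,v_N\in V^1$, and let $\iota_1,\ldots,\iota_N$ be graded derivations of degree $-1$ with $\iota_a(v_b)=\delta_{ab}$. Then $V$ is the exterior algebra over $V^0$ on $v_1,\ldots,v_N$.
\end{Lem}

\begin{proof}
Let $w$ be homogeneous of positive degree, so that $v_1\cdots v_Nw=0$. Apply $\iota_N\cdots\iota_1$ and expand by the Leibniz rule. One term is $w$. In every other nonzero term, some $\iota_a$ acts on $w$, and the factor $v_a$ remains.

Thus $w$ lies in the ideal generated by the $v_a$. By induction on the degree, the $v_a$ generate $V$ over $V^0$. The same expansion shows that $w=0$ if all the $\iota_a$ annihilate $w$. This applies to $w=v_b^2$, so $v_b^2=0$ also in characteristic two. Finally, applying $\iota_{a_i}\cdots\iota_{a_1}$ shows that the products $v_{a_1}\cdots v_{a_i}$ with $a_1<\cdots<a_i$ are linearly independent over $V^0$.
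\end{proof}

\end{document}
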